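\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\vphi}{{\varphi}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{propo}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $\kappa(n,d)$ be the supremum of the numbers $\ve$ such that every Radon measure in $\R^d$
whose $n$-dimensional densities satisfy $0<\Theta^{n,*}\leq(1+\ve)\,\Theta^n_*<\infty$ almost
everywhere is $n$-rectifiable. Preiss proved by compactness that $\kappa(n,d)>0$. We show that, for
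$n\geq2$ and $d\geq n+2$,
$$e^{-C(n)\,d}\leq\kappa(n,d)\leq 7\cdot2^{-(d-n)/2}.$$
The lower bound is deduced from a more general result, in which the density ratios are compared only
at the radii $r$ and $2r$. The same result gives a quantitative form of Marstrand's theorem.
\end{abstract}

\title{The size of the constant in Preiss' theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A Radon measure $\mu$ in $\R^d$ is $n$-rectifiable if it is carried by countably many
$n$-dimensional Lipschitz graphs and is absolutely continuous with respect to the Hausdorff measure
$\HH^n$. For $s>0$, its upper and lower $s$-dimensional densities are
$$\Theta^{s,*}(x,\mu)=\limsup_{r\to0}\frac{\mu(B(x,r))}{r^s},\qquad
\Theta^{s}_*(x,\mu)=\liminf_{r\to0}\frac{\mu(B(x,r))}{r^s}.$$
Suppose that $\mu\neq0$ and that these are equal, positive and finite $\mu$-a.e. Then $s$ is an
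integer, by Marstrand \cite{Mar}, and $\mu$ is $s$-rectifiable, by Preiss \cite{Pr}.

Preiss showed that the two densities need only be close to each other. For integers $1\leq n<d$, let
$\kappa(n,d)$ be the supremum of the $\ve\geq0$ such that every Radon measure in $\R^d$ with
\begin{equation}\label{eqratio}
0<\Theta^{n,*}(x,\mu)\leq(1+\ve)\,\Theta^n_*(x,\mu)<\infty\quad\mbox{for $\mu$-a.e.\ $x$}
\end{equation}
is $n$-rectifiable. By \cite[Corollary 5.5]{Pr}, $\kappa(n,d)>0$.

How large is this constant? For $n=1$, the theorems of Morse and Randolph \cite{MR} and Moore
\cite{Mo} bound it from below independently of $d$. In contrast, Preiss observed that
$\kappa(2,d)\to0$ as $d\to\infty$. See \cite{DeL} for a discussion of the problem. For $n\geq2$, the
positivity of $\kappa(n,d)$ is obtained by a compactness argument in $\R^d$, both in \cite{Pr} and in
the recent simpler proof by Pigati \cite{Pi}. As far as we know, no lower bound with an explicit
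dependence on $d$ was available. We prove that the decay is exactly of exponential order.

\begin{theorem}\label{teomain}
For every integer $n\geq2$ there is a constant $C(n)$ such that
$$e^{-C(n)\,d}\leq\kappa(n,d)\leq 7\cdot2^{-(d-n)/2}\quad\mbox{for all $d\geq n+2$.}$$
\end{theorem}

The lower bound holds under a hypothesis much weaker than \eqref{eqratio}. Put
$$D^s(x,\mu)=\limsup_{r\to0}\left|\frac{\mu(B(x,2r))}{2^s\,\mu(B(x,r))}-1\right|.$$

\begin{theorem}\label{teotwo}
For every $s>0$ there is a constant $C(s)$ with the following property. Let $\mu\neq0$ be a Radon
measure in $\R^d$ such that, for $\mu$-a.e.\ $x$,
$$0<\Theta^s_*(x,\mu)<\infty\qquad\mbox{and}\qquad D^s(x,\mu)\leq e^{-C(s)\,d}.$$
Then $s$ is an integer and $\mu$ is $s$-rectifiable.
\end{theorem}

If $0<\Theta^{s,*}\leq(1+\ve)\Theta^s_*<\infty$ at $x$, then $D^s(x,\mu)\leq\ve$. So Theorem
\ref{teotwo} implies the lower bound in Theorem \ref{teomain}, and also the following.

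\begin{coro}
Suppose that $s>0$ is not an integer and that $0<\Theta^s_*(x,\mu)<\infty$ for $\mu$-a.e.\
$x\in\R^d$. Then $\Theta^{s,*}(x,\mu)>(1+e^{-C(s)d})\,\Theta^s_*(x,\mu)$ for $\mu$-a.e.\ $x$.
\end{coro}

Indeed, restricting $\mu$ to a Borel set does not change the densities at almost any point of that
set.

Our starting point is the work of Tolsa and Toro \cite{TT}. They proved Theorem \ref{teotwo} in the
case when $s$ is an integer, $D^s=0$ and the upper density is finite. Their idea, which builds on
\cite{CGLT}, is to control differences of densities at consecutive scales, to transfer this control
to Gaussian averages, and to study those averages on tangent measures. They conclude by appealing to
Preiss' results on uniform measures, which are not quantitative in $d$. We follow their first steps
and replace the last one by two new ones.

The first is a square function estimate for the gradients of the Gaussian averages. At a given point,
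the gradients taken at well separated scales are almost orthogonal, so at most $d$ of them can be
large. Among $Cd$ scales we then find a ball where the support is nearly flat. This is the only place
where $d$ enters. The second step shows, with constants independent of $d$, that a single such ball
contains a piece of a Lipschitz graph. Neither Preiss' theorem nor the Marstrand--Mattila criterion is
used.

Several ingredients have precedents. Gaussian moments and their Taylor expansions come from
\cite{Pr}. A qualitative argument combining orthogonality between scales with finite dimensionality
appears in \cite{Pi}. The passage from vanishing centers of mass to flatness is due to Mattila and
Preiss \cite{MP}. The comparison of a measure with its projection is in the spirit of Allard
\cite{Al} and of \cite{Pi}, from which we also take the interpolation device in the proof of Lemma
\ref{lemlocal}(b). The stopping time argument is of the type used by David and Semmes \cite{DS}. The
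upper bound is a computation with a variant of Preiss' example, and we claim no novelty for its idea.
The boxes on which it is based also occur in \cite{Ni}.

We do not compute $C(n)$, which comes in part from a compactness argument in $\R^n$. We do not know
whether $d^{-1}\log\kappa(n,d)$ converges, nor the true order of the constant for non-integer $s$.

Throughout, $c$ denotes a constant that depends only on $s$ (or $n$), and never on $d$. We write
$A\lesssim B$ if $A\leq c\,B$.

\section{Preliminaries}

\subsection{Notation}
The balls $B(x,r)$ are closed, and $U(x,r)$ is the corresponding open ball. We write $\LL^n$ for
Lebesgue measure and $\omega_n$ for the volume of the unit ball of $\R^n$. We set
$T_{x,r}(y)=(y-x)/r$.

\subsection{Blow-ups}
Fix $s>0$ and $0<\ve<1/2$. A Radon measure $\nu$ is called \emph{$\ve$-regular} if $0\in\supp\nu$,
$\nu(U(0,1))\leq1+\ve$, and, for all $x\in\supp\nu$ and $r>0$,
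\begin{gather}
\nu(B(x,r))\geq r^s,\label{eqlow}\\
\bigl|\nu(B(x,2r))-2^s\nu(B(x,r))\bigr|\leq\ve\,2^s\,\nu(B(x,r)).\label{eqdoub}
\end{gather}

\begin{lemma}\label{lemblow}
Let $P$ be a Borel set with $\mu(P)>0$ on which $0<\Theta^s_*(\cdot,\mu)<\infty$ and
$D^s(\cdot,\mu)<\ve$. There are a compact set $E_0\subset P$, a point $x_0\in E_0$, a number $a>0$
and radii $t_k\to0$ such that $\mu_k=(a\,t_k^s)^{-1}\,T_{x_0,t_k}\#\mu$ and $E_k=T_{x_0,t_k}(E_0)$
have these properties.
\begin{itemize}
\item[(a)] $\mu_k$ satisfies \eqref{eqlow} and \eqref{eqdoub} for $x\in E_k$ and $r\leq R_k$, where
$R_k\to\infty$.
\item[(b)] $\mu_k(B(0,R)\setminus E_k)\to0$ for each $R>0$.
\item[(c)] $\mu_k$ converges weakly to an $\ve$-regular measure $\nu$.
\item[(d)] Each point of $\supp\nu$ is a limit of points $z_k\in E_k$, and each cluster point of such
a sequence lies in $\supp\nu$.
\end{itemize}
\end{lemma}

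\begin{proof}
For each $x\in P$ there are rational numbers $a,t_0>0$ such that $\Theta^s_*(x,\mu)<(1+\ve)a$ and such
that $a^{-1}\mu$ satisfies \eqref{eqlow} and \eqref{eqdoub} at $x$ for $r\leq t_0$. So one pair
$a,t_0$ works on a compact set $E_0\subset P$ of positive measure, and (a) follows.

Let $x_0$ be a $\mu$-density point of $E_0$, and choose $t_k\to0$ with
$\mu(B(x_0,t_k))\leq(1+\ve)a\,t_k^s$. By (a), the $\mu_k$ are bounded on each ball. This gives (b)
and, along a subsequence, a weak limit $\nu$ with $\nu(U(0,1))\leq1+\ve$. The first claim in (d)
follows from (b), and the second from the lower bound in (a). Hence \eqref{eqlow} and \eqref{eqdoub}
hold at each $x\in\supp\nu$ for all but countably many $r$, and so for all $r$ by right continuity.
\end{proof}

\section{There is a flat ball if $\ve$ is exponentially small}\label{secflat}

This section is devoted to the following result.

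\begin{propo}\label{propflat}
Let $s>0$ and let $\delta>0$ be small enough in terms of $s$. There is $C_1=C_1(s,\delta)$ such that,
if $\nu$ is an $\ve$-regular measure in $\R^d$ with $\ve\leq e^{-C_1d}$, then $s$ is an integer and
there are $x\in\supp\nu$, $r>0$ and an $s$-dimensional subspace $V$ with
\begin{gather}
\nu(B(x,r))\leq(1+\delta)\,r^s,\label{eqflat1}\\
\dist(y-x,V)\leq\delta r\quad\mbox{for all $y\in\supp\nu\cap B(x,r/\delta)$.}\label{eqflat2}
\end{gather}
\end{propo}

Let $M=\supp\nu$ and $\theta(x,r)=r^{-s}\nu(B(x,r))$. We assume that $\ve$ is small in terms of $s$.
If $x\in M$, then doubling or halving $r$ changes $\theta(x,r)$ by a factor of at most
$(1-\ve)^{-1}$. Also, $\theta(x,1)\lesssim1$ for $x\in M\cap B(0,5)$, because
$B(x,1)\subset U(0,8)$. Since $\ve\log(1/\ve)\lesssim1$, we obtain
\begin{equation}\label{eqgrowth}
\nu(B(x,t))\lesssim r^s\,(1+t/r)^{s+1}\quad
\mbox{for $x\in M\cap B(0,5)$, $\ve\leq r\leq4/\ve$, $t>0$.}
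\end{equation}

We consider the Gaussian averages
$$F_r(z)=\frac1{r^s}\int e^{-|y-z|^2/r^2}\,d\nu(y),\qquad
J_r(z)=\frac1{r^s}\int\frac{|y-z|^2}{r^2}\,e^{-|y-z|^2/r^2}\,d\nu(y).$$
For $x,r$ as in \eqref{eqgrowth} and $z\in B(x,r)$, differentiation under the integral sign gives
\begin{equation}\label{eqder}
\|D^kF_r(z)\|+\|D^kJ_r(z)\|\lesssim r^{-k},\qquad 0\leq k\leq3.
\end{equation}
Here the norm is that of multilinear forms, so the constant does not depend on $d$. By
\eqref{eqlow}, $F_r\gtrsim1$ on $M$.

\begin{lemma}\label{lemgauss}
There is $r_*\in[1,2]$ such that, for $x,y\in M\cap B(0,5)$ and every $r=2^{-i}r_*\geq\ve$ with
$i\geq0$ an integer,
\begin{equation}\label{eqconst}
|F_r(x)-F_r(y)|\lesssim\sqrt\ve\qquad\mbox{and}\qquad
\left|\frac{2J_r(x)}{F_r(x)}-s\right|\lesssim\sqrt\ve.
\end{equation}
Further, if $x\in M\cap B(0,1)$ and $\ve\leq t\leq1$, then $\theta(x,r)\leq1+\sqrt\ve$ for some
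$r\in(t/2,t]$.
\end{lemma}

\begin{proof}
Let $G$ be $F$ or $J$, and let $g(t)$ be $e^{-t^2}$ or $t^2e^{-t^2}$ accordingly. As in \cite{TT}, a
difference of Gaussian averages is an average of differences of densities:
$$G_{2r}(x)-G_r(x)=-\int_0^\infty\bigl(\theta(x,2rt)-\theta(x,rt)\bigr)\,t^sg'(t)\,dt.$$
By \eqref{eqdoub} and \eqref{eqgrowth}, this is $O(\ve)$ for $x\in M\cap B(0,5)$ and
$\ve\leq r\leq2/\ve$.

We have $r\,\partial_rF_r=2J_r-sF_r$ and $|F_2(0)-F_1(0)|\lesssim\ve$. So there is $r_*\in[1,2]$ with
$|2J_{r_*}(0)-sF_{r_*}(0)|\lesssim\ve$. Take $R=2^kr_*\in[1/\ve,2/\ve]$. By \eqref{eqder},
$|G_R(x)-G_R(0)|\lesssim\ve$. Going up from $r$ to $R$ at the point $x$, and down from $R$ to $r_*$ at
the point $0$, we get
$$|G_r(x)-G_{r_*}(0)|\lesssim\ve\log(1/\ve)\lesssim\sqrt\ve.$$
This proves \eqref{eqconst}.

For the last claim, take $R=2^k\in[1/\ve,2/\ve]$. Then $\nu(U(0,R))\leq(1+\ve)^{k+1}R^s$ and
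$B(x,R-2)\subset U(0,R)$. Thus $\theta(x,R-2)\leq1+c\,\ve\log(1/\ve)$. It remains to halve the radius
$O(\log(1/\ve))$ times.
\end{proof}

Now we come to the square function estimate. Define
$$b_r(x)=r\,\nabla F_r(x)=\frac2{r^{s+1}}\int(y-x)\,e^{-|y-x|^2/r^2}\,d\nu(y).$$

\begin{lemma}\label{lemsquare}
Given $0<\gamma<1$, there is $w=w(s,\gamma)\in\{\frac12,\frac14,\ldots\}$ such that the following
holds. If $N\geq1$, $\ve\leq w^{2N+2}$ and $\rho_i=w^ir_*$, then
$$\sum_{i=1}^N|b_{\rho_i}(x)|^2\leq N\gamma^2+c\,d\quad\mbox{for all $x\in M\cap B(0,2)$.}$$
\end{lemma}

\begin{proof}
Let $\rho<r$ be two of the radii $\rho_i$. For every $y\in M$,
$$\frac{|b_r(x)\cdot(y-x)|}r\lesssim\sqrt\ve+\frac{|y-x|^2}{r^2}.$$
If $|y-x|\leq r$, this follows from Taylor's formula, \eqref{eqder} and \eqref{eqconst}. Otherwise it
holds because $|b_r(x)|\lesssim1$. Integrating against
$2r\rho^{-s-1}e^{-|y-x|^2/\rho^2}\,d\nu(y)$ and using \eqref{eqgrowth}, we get
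$$|b_r(x)\cdot b_\rho(x)|\lesssim\sqrt\ve\,\frac r\rho+\frac\rho r.$$
Hence, for each $i$,
$$\sum_{j\neq i}|b_{\rho_i}(x)\cdot b_{\rho_j}(x)|\leq c\,\bigl(\sqrt\ve\,w^{-N}+w\bigr)\leq2cw.$$
Choose $w$ with $2cw<\gamma^2$. The vectors $b_{\rho_i}(x)$ of length at least $\gamma$ then have a
strictly diagonally dominant Gram matrix. So they are linearly independent, and there are at most $d$
of them. Since $|b_{\rho_i}(x)|\lesssim1$ for all $i$, the lemma follows.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{propflat}]
Let $\gamma=\gamma(s,\delta)$ be a small constant, to be fixed below, and let
$N=\lceil d/\gamma^2\rceil$. If $C_1$ is large enough, Lemma \ref{lemsquare} applies. Integrating its
conclusion, we find $\rho\in\{\rho_1,\ldots,\rho_N\}$ with
$\int_{B(0,2)}|b_\rho|^2\,d\nu\lesssim\gamma^2$. By Fubini, \eqref{eqlow} and \eqref{eqgrowth}, there
is $x\in M\cap B(0,1)$ with
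$$\int_{B(x,\rho)}|b_\rho|^2\,d\nu\lesssim\gamma^2\rho^s.$$
On $B(x,\rho)$ the function $b_\rho$ is bounded and $(c/\rho)$-Lipschitz. So if
$y\in M\cap B(x,\rho/2)$ and $\alpha=|b_\rho(y)|$, then $|b_\rho|\geq\alpha/2$ on a ball
$B(y,\alpha\rho/c)\subset B(x,\rho)$. By \eqref{eqlow}, $\alpha^{s+2}\lesssim\gamma^2$. That is,
\begin{equation}\label{eqsmallb}
|b_\rho|\lesssim\gamma^{2/(s+2)}\quad\mbox{on $M\cap B(x,\rho/2)$.}
\end{equation}

Consider the positive semidefinite matrix
$$Q=\frac2{F_\rho(x)\,\rho^{s+2}}\int(y-x)\otimes(y-x)\,e^{-|y-x|^2/\rho^2}\,d\nu(y).$$
We have $\rho^2D^2F_\rho(x)=2F_\rho(x)(Q-I)$, and $|\tr Q-s|\lesssim\sqrt\ve$ by \eqref{eqconst}. Let
$n=\lfloor s\rfloor$, and let $V$ be spanned by the eigenvectors of $Q$ with eigenvalue larger than
$\frac{s+n+1}{2(n+1)}$. This number is less than $1$, and $\tr Q<(s+n+1)/2$ if $\ve$ is small. Thus
$\dim V\leq n$ and $\dist(z,V)\lesssim|(Q-I)z|$ for all $z$. Taylor's formula for $b_\rho$ and
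\eqref{eqsmallb} now give, for $0<t\leq1/2$,
$$\dist(y-x,V)\leq c\,\bigl(\gamma^{2/(s+2)}+t^2\bigr)\rho\quad\mbox{for $y\in M\cap B(x,t\rho)$.}$$

Choose first $t$ and then $\gamma$, depending only on $s$ and $\delta$, so that the right side is at
most $\delta^2t\rho/2$. If $C_1$ is large, then $\ve\leq\delta t\,w^N$ and $\sqrt\ve\leq\delta$. So
Lemma \ref{lemgauss} gives $r\in(\delta t\rho/2,\,\delta t\rho]$ satisfying \eqref{eqflat1}. This $r$
also satisfies \eqref{eqflat2}.

Finally, let $k=\dim V\leq s$. By \eqref{eqflat2}, $M\cap B(x,r)$ is covered by $c\,\delta^{-k}$ balls
of radius $4\delta r$ centered in $M\cap B(x,r)$. By \eqref{eqdoub} and \eqref{eqflat1}, and since
$\ve\leq\delta$, each of them has measure at most $c\,(\delta r)^s$. Then \eqref{eqlow} gives
$1\lesssim\delta^{s-k}$. For $\delta$ small in terms of $s$, this forces $k=s$.
\end{proof}

\section{A flat ball contains a piece of a Lipschitz graph}\label{secgraph}

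In this section no constant depends on $d$.

\begin{propo}\label{propgraph}
For each integer $n\geq1$ there is $\delta=\delta(n)>0$ with the following property. Let $\mu$ be a
Radon measure in $\R^d$, $V$ an $n$-dimensional subspace, and $E\subset B_0=B(0,1/\delta)$ a compact
set containing $0$. Suppose that
\begin{itemize}
\item[(i)] $\mu(B(x,r))\geq\omega_nr^n$ and $|\mu(B(x,2r))-2^n\mu(B(x,r))|\leq\delta\,\mu(B(x,r))$
for all $x\in E$ and $0<r\leq1/\delta$;
\item[(ii)] $\mu(B(0,1+\delta))\leq(1+\delta)^{n+1}\omega_n$;
\item[(iii)] $\mu(B_0\setminus E)\leq\delta$, and $\dist(x,V)\leq\delta$ for all $x\in E$.
\end{itemize}
Then there is a Lipschitz graph $\Gamma$ over $V$ with $\mu(E\cap\Gamma)>0$.
\end{propo}

We identify $V$ with $\R^n$ and write $D(p,r)$ for its closed balls. Let $\pi$ be the orthogonal
projection onto $V$, and put $x^\perp=x-\pi x$. We set
$$S=\pi(E),\qquad\sigma=\pi\#(\mu|_E),\qquad\beta=\pi\#(\mu|_{B_0\setminus E}),$$
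and, for $A\subset V$,
$$h(A)=\diam\{x^\perp:\,x\in E,\ \pi x\in A\},$$
with $h(A)=0$ if the set is empty.

The plan is the following. While $E$ stays flat, the smoothed density of $\sigma$ is essentially at
least $1$. Where $E$ first tilts or bends, it exceeds $1$ by a definite amount. Since it is close to
$1$ at the top scale, the second event is rare.

\subsection{A kernel adapted to a random walk}
Fix a smooth, radial, radially non-increasing probability density $\psi$ on $\R^n$, supported in
$D(0,9)$, such that $\psi(p)=a_0-b_0|p|^2>0$ on $D(0,5)$ for some $a_0,b_0>0$. Let
$\xi_0,\xi_1,\ldots$ be independent random vectors with density $\psi$, and put
$$r_j=10^{-j},\qquad Z_0=0,\qquad Z_{j+1}=Z_j+r_j\,\xi_j.$$
Then $|Z_k-Z_j|\leq10r_j$ for $j\leq k\leq\infty$.

Let $\vphi$ be the density of $Z_\infty$. It is smooth and supported in $D(0,10)$. It is radial and
non-increasing, since convolution preserves these properties. As $|Z_\infty-\xi_0|\leq1$, it has the
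form $a_1-b_0|p|^2$ on $D(0,4)$. We extend $\vphi$ to $\R^d$ as a radial function with the same
profile. Then
\begin{equation}\label{eqphi}
\vphi(\pi z)\geq\vphi(z)\quad\mbox{for all $z$,}\qquad
\vphi(\pi z)=\vphi(z)+b_0|z^\perp|^2\quad\mbox{if $|z|\leq4$.}
\end{equation}
Write $\vphi_r=r^{-n}\vphi(\cdot/r)$, and likewise for $\psi$. The functions
$u_j=\sigma*\vphi_{r_j}$ on $V$ satisfy
\begin{equation}\label{eqmart}
u_j=\psi_{r_j}*u_{j+1}.
\end{equation}
Hence $u_j(Z_j)$ is a martingale.

\subsection{The projected measure is close to a multiple of Lebesgue measure}

\begin{lemma}\label{lemleb}
For each $\eta>0$ there is $\gamma=\gamma(n,\eta)\in(0,1)$ with the following property. Let $\tau$ be
a Radon measure in $\R^n$ with $\tau(D(0,1))=\omega_n$. Suppose that, for all
$q\in(\{0\}\cup\supp\tau)\cap D(0,1/\gamma)$ and $0<t\leq1/\gamma$,
\begin{align*}
\tau(D(q,2t))&\leq(2^n+\gamma)\,\tau(D(q,t+\gamma))+\gamma,\\
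(2^n-\gamma)\,\tau(D(q,t))&\leq\tau(D(q,2t+\gamma))+\gamma.
\end{align*}
Then $\dist(\cdot,\supp\tau)\leq\eta$ and $|\tau*\vphi-1|+\|D^2(\tau*\vphi)\|\leq\eta$ on $D(0,30)$.
\end{lemma}

\begin{proof}
It is enough to show that if $\tau_k$ satisfies the hypotheses with $\gamma_k\to0$, then a subsequence
converges weakly to $\LL^n$. The first inequality, with $q=0$, bounds the $\tau_k$ on each ball. A
weak limit $\tau$ is non-zero and satisfies
$$\tau(D(q,2t))=2^n\tau(D(q,t))\quad\mbox{for all $q\in\supp\tau$ and $t>0$.}$$
So its upper density is finite, and $\tau=f\LL^n$. At a Lebesgue point $q$ with $f(q)>0$, iteration
gives $\tau(D(q,t))=f(q)\,\omega_nt^n$ for all $t$. Letting $t\to\infty$, we see that $f(q)$ is the
same at all such points. The same identity then shows that $f>0$ a.e. So $f$ is constant, and the
normalization gives $f=1$.
\end{proof}

\begin{lemma}\label{lemslab}
Let $\gamma=\gamma(n,\eta)$ and $c_n=2^{-n-2}\min(1,\omega_n)$, and suppose that $\delta\leq\gamma$.
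Let $q_0\in S$ and $\rho>0$ be such that $D=D(q_0,4\rho/\gamma)$ is contained in $D(0,1/(4\delta))$
and
$$h(D)\leq\gamma\rho/2,\qquad\beta(D)\leq c_n\gamma\rho^n.$$
Put $A=\sigma(D(q_0,\rho))/(\omega_n\rho^n)$. Then, on $D(q_0,30\rho)$,
$$\dist(\cdot,S)\leq\eta\rho,\qquad
|\sigma*\vphi_\rho-A|+\rho^2\|D^2(\sigma*\vphi_\rho)\|\leq\eta A.$$
\end{lemma}

\begin{proof}
Write $h=h(D)$. If $x\in E$, $q=\pi x$ and $D(q,t)\subset D$, then
$$\mu(B(x,t))-\beta(D)\leq\sigma(D(q,t))\leq\mu(B(x,t+h)).$$
In particular $A\geq1/2$, by (i). For $q\in S\cap D(q_0,\rho/\gamma)$ and $t\leq\rho/\gamma$, these
inequalities and (i) yield
\begin{align*}
\sigma(D(q,2t))&\leq(2^n+\delta)\,\bigl[\sigma(D(q,t+h/2))+\beta(D)\bigr],\\
(2^n-\delta)\,\sigma(D(q,t))&\leq\sigma(D(q,2t+2h))+\beta(D).
\end{align*}
So Lemma \ref{lemleb} applies to $\tau=(A\rho^n)^{-1}\,T_{q_0,\rho}\#\sigma$.
\end{proof}

\subsection{Estimates at admissible scales}
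We fix some parameters, in the following order. First, $\lambda>0$ is a small constant depending on
$n$, to be chosen at the end of the section. Next we set
$$\gamma_0=\gamma(n,1/2),\qquad K=200/\gamma_0,\qquad
\eta=\min\Bigl(\frac12,\frac\lambda{8K^2}\Bigr),\qquad\gamma=\gamma(n,\eta),$$
and we take an integer $m\geq2$ with $10^m\geq20+4/\gamma$. Then $H>0$ is taken small in terms of all
of these, and finally $\delta$ is taken small in terms of $H$.

Let $|q|\leq20$ and $i\geq-m$. The pair $(q,i)$ is \emph{bad} if
\begin{equation}\label{eqbad}
h(D(q,r_i))>Hr_i\qquad\mbox{or}\qquad\beta(D(q,r_i))>H^{n+3}r_i^n.
\end{equation}
By (iii), if $\delta$ is small there are no bad pairs with $i\leq4$. For $|p|\leq20$ and $j\geq0$, we
call $(p,j)$ \emph{admissible} if no pair $(p,i)$ with $i\leq j-2$ is bad.

\begin{lemma}\label{lemlocal}
There is $c_1=c_1(n)>0$, independent of $\lambda$ and $H$, such that for every admissible pair
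$(p,j)$:
\begin{itemize}
\item[(a)] $\dist(p',S)\leq KHr_j$ for all $p'\in D(p,r_j)$;
\item[(b)] $u_j(p)\geq1-\lambda H^2$;
\item[(c)] if $h(D(p,r_j))>Hr_j$, then $u_j(q)\geq1+c_1H^2$ for some $q\in D(p,r_j)$.
\end{itemize}
\end{lemma}

\begin{proof}
We argue by induction on $j$, and write $r=r_j$ and $\rho=KHr$. There is a point
$q_0\in S\cap D(p,20r)$. For $j=0$ we take $q_0=0$, and for $j\geq1$ we use (a) for the pair
$(p,j-1)$.

The pair $(p,j-m)$ is not bad and $H$ is small. So Lemma \ref{lemslab} applies at the point $q_0$ and
the radius $r$. For some $A>0$ it gives
\begin{equation}\label{eqcoarse}
\dist(\cdot,S)\leq r,\qquad|u_j-A|+r^2\|D^2u_j\|\leq\eta A\qquad\mbox{on $D(p,10r)$.}
\end{equation}
The pair $(p,j-2)$ is not bad either, which means that
\begin{equation}\label{eqnotbad}
h(D(p,100r))\leq100Hr=\gamma_0\rho/2,\qquad\beta(D(p,100r))\leq H^3(100Hr)^n\leq H^3\rho^n.
\end{equation}

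To prove (a), let $q\in S$ be nearest to $p'$, so that $q\in D(p,2r)$. By \eqref{eqnotbad}, Lemma
\ref{lemslab} applies at the point $q$ and the radius $\rho$, with $1/2$ in place of $\eta$. Thus each
point of $D(q,\rho)$ is within $\rho/2$ of $S$. If $|p'-q|>\rho$, the point of the segment $[q,p']$ at
distance $\rho$ from $q$ would be at distance $\rho$ from $S$. So $|p'-q|\leq\rho$.

Next let $x\in E$ with $\pi x\in D(p,2r)$. By the lower bound in (i) and the monotonicity of $\vphi$,
we have $\int\vphi_r(x-y)\,d\mu(y)\geq1$. By \eqref{eqnotbad}, the part of this integral over the
complement of $E$ is at most $cH^3$. Since $u_j(\pi x)=\int_E\vphi_r(\pi(x-y))\,d\mu(y)$, we deduce
from \eqref{eqphi} that
\begin{equation}\label{eqexcess}
u_j(\pi x)\geq1-cH^3+\frac{b_0}{r^{n+2}}\int_{E\cap B(x,4r)}|x^\perp-y^\perp|^2\,d\mu(y).
\end{equation}

We turn to (b). If $A\geq2$, then $u_j(p)\geq1$ by \eqref{eqcoarse}. So assume that $A<2$. Take a unit
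vector $e$ with $\nabla u_j(p)=-|\nabla u_j(p)|\,e$. By (a) there is $q\in S$ with
$|q-(p+\rho e)|\leq\rho$. Then $|q-p|\leq2\rho$ and $\nabla u_j(p)\cdot(q-p)\leq0$. By
\eqref{eqexcess}, Taylor's formula and \eqref{eqcoarse},
$$1-cH^3\leq u_j(q)\leq u_j(p)+4\eta K^2H^2\leq u_j(p)+\lambda H^2/2.$$
This gives (b) for $H$ small.

For (c), take $x,x'\in E$ projecting into $D(p,r)$ with $|x^\perp-x'^\perp|>Hr$. By \eqref{eqnotbad}
and (i), we have $|x-x'|\leq3r$ and $\mu(E\cap B(x,r))\geq\omega_nr^n/2$. Every $y\in E\cap B(x,r)$
lies in $B(x',4r)$ and satisfies
$$|x^\perp-y^\perp|^2+|x'^\perp-y^\perp|^2\geq H^2r^2/2.$$
Adding \eqref{eqexcess} for $x$ and for $x'$, we find that one of $u_j(\pi x)$, $u_j(\pi x')$ is at
least $1-cH^3+b_0\omega_nH^2/8$.
\end{proof}

\subsection{The stopping time argument}

\begin{proof}[\bf Proof of Proposition \ref{propgraph}]
Call a bad pair $(q,i)$ \emph{maximal} if there is no bad pair $(q',i')$ with $i'<i$ and
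$|q-q'|\leq30r_{i'}$. Starting from any bad pair $(p,j)$ and passing repeatedly to such a pair
$(q',i')$, we reach a maximal pair $(q,i)$ with $|p-q|\leq34r_i$.

For each $i$, consider the points $q\in D(0,2)$ such that $(q,i)$ is maximal. Select among them a
subset with mutual distances larger than $30r_i$ which cannot be enlarged. Let $\MM$ be the family of
all the selected pairs. It has two properties:
\begin{itemize}
\item the balls $D(q,11r_i)$, $(q,i)\in\MM$, are pairwise disjoint;
\item if $|p|\leq1$ and $(p,j)$ is bad for some $j$, then $p\in D(q,64r_i)$ for some $(q,i)\in\MM$.
\end{itemize}
Let $\MM_1$ consist of the pairs in $\MM$ that satisfy the first condition in \eqref{eqbad}. For the
others, (iii) gives
\begin{equation}\label{eqpack1}
\sum_{(q,i)\in\MM\setminus\MM_1}r_i^n\leq\delta\,H^{-n-3}.
\end{equation}

To estimate the sum over $\MM_1$, put $v_j=u_j-1+\lambda H^2$. By (ii) and (iii),
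$\sigma(D(0,1))\leq(1+\delta)^{n+1}\omega_n$. We apply Lemma \ref{lemslab} with $q_0=0$, $\rho=1$ and
$\lambda H^2/4$ in place of $\eta$. If $\delta$ is small enough, this is legitimate and gives
\begin{equation}\label{eqtop}
v_0(0)\leq2\lambda H^2.
\end{equation}

Let $(q,i)\in\MM_1$. By maximality, $(q,i)$ is admissible, and so is $(p,i+1)$ for every
$p\in D(q,10r_i)$. By Lemma \ref{lemlocal}, $v_{i+1}\geq0$ on $D(q,10r_i)$, and
$v_i(\tilde q)\geq c_1H^2$ for some $\tilde q\in D(q,r_i)$. Then \eqref{eqmart} implies that
$$\int_{D(q,10r_i)}v_{i+1}\,d\LL^n\gtrsim H^2r_i^n.$$
The density of $Z_{i+1}$ is bounded below on $D(0,3)$ by the minimum of $\psi$ on $D(0,4)$. So the
event $\Omega_{q,i}=\{Z_{i+1}\in D(q,10r_i)\}$ satisfies
\begin{equation}\label{eqgain}
\EE\bigl[v_{i+1}(Z_{i+1})\,\chi_{\Omega_{q,i}}\bigr]\gtrsim H^2r_i^n.
\end{equation}
On $\Omega_{q,i}$ we have $Z_\infty\in D(q,11r_i)$, so these events are pairwise disjoint.

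Let $T_1$ be the first $j\geq0$ for which there is a bad pair $(q',i')$ with $i'\leq j-1$ and
$|Z_j-q'|<10r_j$, and let $T_1=\infty$ if there is none. Since $|Z_{j+1}-Z_j|\leq9r_j$, the pair
$(Z_j,j)$ is admissible for every finite $j\leq T_1$. Thus $v_j(Z_j)\geq0$ for those $j$.

We claim that $T_1\geq i+1$ on $\Omega_{q,i}$. Indeed, on this event $|Z_j-q|\leq20r_j$ for $j\leq i$.
If $T_1=j\leq i$, the corresponding bad pair would satisfy $i'<i$ and $|q-q'|\leq30r_{i'}$. This
contradicts the maximality of $(q,i)$.

Define $T=i+1$ on $\Omega_{q,i}$, for $(q,i)\in\MM_1$, and $T=T_1$ elsewhere. This is a stopping time,
being the minimum of $T_1$ and the time at which one of the events $\Omega_{q,i}$ occurs. So
$v_{j\wedge T}(Z_{j\wedge T})$ is a non-negative martingale. Taking expectations, letting
$j\to\infty$, and using \eqref{eqgain} and \eqref{eqtop}, we obtain
\begin{equation}\label{eqpack2}
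\sum_{(q,i)\in\MM_1}r_i^n\lesssim H^{-2}\,v_0(0)\lesssim\lambda.
\end{equation}
The implicit constants here do not depend on $\lambda$.

We now fix $\lambda$, and later $\delta$, so small that by \eqref{eqpack1} and \eqref{eqpack2} the
balls $D(q,64r_i)$, $(q,i)\in\MM$, have total measure at most $\omega_n/2$. Then there is a compact set
$G\subset D(0,1)$ with $\LL^n(G)>0$ such that no pair $(p,j)$ with $p\in G$ is bad. By Lemma
\ref{lemlocal}(a), $G\subset S$. If $x,x'\in E$ project into $G$, the failure of \eqref{eqbad} at all
scales gives
$$|x^\perp-x'^\perp|\leq10H\,|\pi x-\pi x'|.$$
So $E\cap\pi^{-1}(G)$ lies on a Lipschitz graph, and its $\HH^n$ measure is at least $\LL^n(G)$. By the
lower bound in (i) and \cite[Theorem 6.9]{Mat}, its $\mu$ measure is positive.
\end{proof}

\section{Proof of Theorem \ref{teotwo}}

Choose a small $\delta>0$ depending on $s$. If $s$ is an integer, we also require that $\delta$ be
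the constant of Proposition \ref{propgraph}, whose proof works for all sufficiently small $\delta$.
Let $\ve=e^{-C_1d}$, where $C_1=C_1(s,\delta/4)$ is given by Proposition \ref{propflat} and is so
large that $2^s\ve\leq\delta$. We take $C(s)=C_1+1$, so that $D^s(x,\mu)<\ve$ for $\mu$-a.e.\ $x$.

By Lemma \ref{lemblow} there is an $\ve$-regular measure in $\R^d$. So $s$ is an integer $n$, by
Proposition \ref{propflat}.

Suppose that $\mu$ is not carried by countably many $n$-dimensional Lipschitz graphs. Then there is a
Borel set $P$ with $\mu(P)>0$ that meets each such graph in a $\mu$-null set, and on which the
hypotheses of Lemma \ref{lemblow} hold. Let $\mu_k$, $E_k$ and $\nu$ be given by that lemma. Let $x$,
$r$ and $V$ be given by Proposition \ref{propflat} for $\nu$, with $\delta/4$ in place of $\delta$.

Take $z_k\in E_k$ with $z_k\to x$, put $\ell=r/(1+\delta)$, and set
$$\tilde\mu_k=\omega_n\ell^{-n}\,T_{z_k,\ell}\#\mu_k,\qquad
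\tilde E_k=T_{z_k,\ell}(E_k)\cap B(0,1/\delta).$$
For large $k$, these satisfy the hypotheses of Proposition \ref{propgraph}. Condition (i) follows from
Lemma \ref{lemblow}(a). Condition (ii) follows from \eqref{eqflat1}, since
$\limsup_k\mu_k(B(z_k,r))\leq\nu(B(x,r))$. Condition (iii) follows from \eqref{eqflat2} and Lemma
\ref{lemblow}(b),(d). So some Lipschitz graph meets $P$ in a set of positive measure, which is a
contradiction.

It remains to check absolute continuity. On a Lipschitz graph $\Gamma$, the singular part of
$\mu|_\Gamma$ with respect to $\HH^n|_\Gamma$ is carried by the points where
$\Theta^n_*(\cdot,\mu)=\infty$. Hence it vanishes, and $\mu$ is $n$-rectifiable.\qed

\section{Proof of the upper bound in Theorem \ref{teomain}}

Let $m=d-n+2\geq4$ and $q=2^{-m/2}\leq1/4$. Let $e_1,\ldots,e_m$ be the standard basis of $\R^m$, with
indices taken modulo $m$. For sequences $a,a'\in\{0,1\}^{\mathbb N}$, put
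$$f(a)=\sum_{k\geq1}a_k\,2^{-k/2}\,e_k,\qquad\Delta(a,a')=\sum_{k\geq1}|a_k-a_k'|\,2^{-k}.$$

Consider a residue class modulo $m$ in which $a$ and $a'$ first differ at the index $k$. The absolute
value of the corresponding coordinate of $f(a)-f(a')$ lies between $2^{-k/2}\frac{1-2q}{1-q}$ and
$2^{-k/2}\frac1{1-q}$. The contribution of this class to $\Delta(a,a')$ lies between $2^{-k}$ and
$2^{-k}/(1-q^2)$. Summing over the classes,
\begin{equation}\label{eqdist}
A_-\,\Delta(a,a')\leq|f(a)-f(a')|^2\leq A_+\,\Delta(a,a'),
\end{equation}
where
$$A_-=\frac{(1-q^2)(1-2q)^2}{(1-q)^2},\qquad A_+=\frac1{(1-q)^2}.$$
The quotient $A_+/A_-$ is a convex function of $q\in[0,1/4]$, with values $1$ and $64/15$ at the
endpoints. So $A_+/A_-\leq1+14q$.

Let $\mu_0$ be the image under $f$ of the uniform product measure, and let $X=\supp\mu_0$. For fixed
$a$ and random $a'$, the number $\Delta(a,a')$ is uniformly distributed on $[0,1]$. Thus
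$$r^2/A_+\leq\mu_0(B(x,r))\leq r^2/A_-\quad\mbox{for all $x\in X$ and $r^2\leq A_-$.}$$
By Fubini, the measure $\mu=\mu_0\times\LL^{n-2}$ in $\R^d$ satisfies
$$c\,r^n/A_+\leq\mu(B(x,r))\leq c\,r^n/A_-$$
for all $x\in\supp\mu$ and the same radii, with the same $c$ on both sides. So \eqref{eqratio} holds
with $\ve=14q=7\cdot2^{-(d-n)/2}$.

Suppose that $\mu$ is $n$-rectifiable. Then it has a flat tangent measure at some point. By the lower
bound just proved, the corresponding blow-ups of $X\times\R^{n-2}$ converge to an $n$-plane. Hence
some blow-ups of $X$ converge to a set that contains a line. But by \eqref{eqdist}, for each $k$ the set
$X$ is a union of $2^k$ pieces of diameter at most $(A_+2^{-k})^{1/2}$, at mutual distances at least
$(A_-2^{-k})^{1/2}$. So no limit of blow-ups of $X$ contains a line. This contradiction shows that
$\kappa(n,d)\leq7\cdot2^{-(d-n)/2}$.\qed

\end{document}
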